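\documentclass[a4paper,10pt]{article}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cut}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{No infinite spin for partial collisions with attracting and repelling forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the infinite spin problem for $n$ bodies in $\R^d$ with the potential $\sum c_{ij}|q_i-q_j|^{-\alpha}$, where the couplings $c_{ij}$ may have any signs, as they do for charged particles. We show that for rational $\alpha\in(0,2)$, and so for Newton and Coulomb forces, there is no infinite spin at any partial or total collision. The normalized configuration of every colliding cluster, and of every subset of it, has finite length. Nothing is assumed about the masses, the couplings or the limiting shapes. The bound $\alpha<2$ is optimal.

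The proof shows that a collision orbit lies in a Hardy field. It combines an energy estimate, valid arbitrarily close to the singular set of the potential, with a construction of non-oscillating germs that touch a given function infinitely often.
\end{abstract}

\section{Introduction}

We consider $n$ point masses $m_i>0$ at positions $q_i\in\R^d$, which move according to
\begin{equation}\label{eq:nbody}
m_i\ddot q_i=\frac{\partial U}{\partial q_i}(q),\qquad U(q)=\sum_{i<j}\frac{c_{ij}}{|q_i-q_j|^{\alpha}} .
\end{equation}
The \emph{couplings} $c_{ij}$ are arbitrary real numbers. For $\alpha=1$, the choice $c_{ij}=m_im_j$ is the gravitational problem, and $c_{ij}=m_im_j-e_ie_j$ describes bodies with charges $e_i$. Let $\Delta$ be the set of configurations in which two bodies coincide. A solution $q:[t_0,T)\to\R^{dn}\setminus\Delta$ \emph{ends in a collision} if it converges to a point of $\Delta$ as $t\to T$. Bodies with a common limit form a \emph{cluster}. The collision is \emph{total} if there is one cluster and \emph{partial} otherwise.

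For a set $S$ of at least two bodies, with center of mass $\bar q_S$, put
\[
r_S^2=\sum_{i\in S}m_i|q_i-\bar q_S|^2,\qquad \hat q_S=\Big(\frac{q_i-\bar q_S}{r_S}\Big)_{i\in S}.
\]
We call $\hat q_S$ the \emph{normalized configuration} of $S$. In the gravitational problem, the normalized configuration of a colliding cluster approaches the set of central configurations \cite{Ch18,Sp70,GSZ}. This set is invariant under rotations, and the \emph{infinite spin problem} asks whether $\hat q_S$ converges to a single point.

Moeckel and Montgomery \cite{MM} proved convergence for planar total collisions whose limiting shape is isolated. Gierzkiewicz, Schaefer and Zgliczy\'nski \cite{GSZ} extended this to planar partial collisions; see also \cite{WY25}. Total collisions in higher dimensions were treated in \cite{PZ,YZ}, the second paper allowing attracting potentials with $0<\alpha<2$. Wang and Yu \cite{WY26} recently settled the gravitational problem in all dimensions, without the isolation assumption. The question for non-attracting potentials is raised by Duignan and Quaschner \cite[Section 6]{DQ}.

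The proofs for gravitational partial collisions rest on three facts. The size of a cluster is of order $(T-t)^{2/3}$, its normalized configuration stays away from $\Delta$, and the other bodies exert only a negligible tidal force. None of these is available for \eqref{eq:nbody}. For example, charges $4,-1,4$ equally spaced on a line are in electrostatic equilibrium at every scale. Such a group can shrink faster than the cluster containing it. Its motion can also be governed by the external field, which in turn depends on other clusters colliding at the same moment. Our main result covers all these situations.

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,2)$ be rational, and let the dimension, the masses and the couplings be arbitrary. Suppose that a solution of \eqref{eq:nbody} ends in a partial or total collision at time $T$. Then for every set $S$ of at least two bodies the curve $\hat q_S$ has finite length on $[t_0,T)$, and so converges. In particular no cluster, and no pair of bodies inside a cluster, spins infinitely often.
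\end{theorem}

For gravitational clusters the limit is a central configuration by the classical results above, so Theorem~\ref{thm:main} contains the main theorem of \cite{GSZ} and the collision theorem of \cite{WY26}. The upper bound on $\alpha$ cannot be relaxed.

\begin{theorem}\label{thm:sharp}
For every $\alpha\ge2$ there are masses, couplings and a planar partial collision in which a cluster of two bodies makes infinitely many turns.
\end{theorem}

For $\alpha=2$ this is the classical logarithmic spiral. For $\alpha>2$ our example is a pair with zero mutual coupling, made to spin by a simultaneous collision elsewhere. Irrational $\alpha<2$ are not covered by our proof, which uses that $U$ is semialgebraic. That is, however, the only property of $U$ needed for the following statement, from which Theorem~\ref{thm:main} follows.

\begin{theorem}\label{thm:hardy}
Let $U$ be a semialgebraic $C^1$ function on an open set $\Omega\subset\R^N$. Let $x:(0,t_0]\to\Omega$ solve $\ddot x=\nabla U(x)$, with $\int_0^t|\dot x|^2=O(t^\nu)$ for some $\nu>0$. Then the germs at $0^+$ of $t,x_1,\dots,x_N$ lie in a Hardy field.
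\end{theorem}

Let us describe the proof. We write $x=\gamma+\rho y$, where $\gamma$ and $\rho$ are arbitrary germs from a Hardy field. After a change of time we obtain
\begin{equation}\label{eq:resc}
y''-\chi(\tau)y'=\nabla_yF(z(\tau),y)+g(\tau),\qquad \chi\to1,
\end{equation}
where $F$ is semialgebraic, the parameters $z$ do not oscillate, and $g$ is exponentially small. This is done in Section~\ref{sec:resc}. In Sections~\ref{sec:slow} and~\ref{sec:energy} we prove that $y$ converges whenever it is bounded and has bounded action on unit intervals. No bound on $F$ or its derivatives is assumed. In Section~\ref{sec:touch} we construct Hardy germs that touch a given function infinitely often. In Section~\ref{sec:spin} we choose $\gamma$ to touch every coordinate of $x$, and choose $\rho$ to match the size of $x-\gamma$. The convergence of $y$ then forces $x=\gamma$.

The last step of the convergence proof is a {\L}ojasiewicz argument, as in \cite{HJ,MM,WY26}, with a control function in the spirit of \cite{KMP}. The idea of testing Newton's equation against a monotone vector field adapted to the potential is due to Palamodov \cite{Pal}. We construct such fields only at finitely many points at a time, and combine them using a theorem of Fefferman and Shvartsman \cite{FS}. Section~\ref{sec:touch} relies on the work of Aschenbrenner, van den Dries and van der Hoeven. Its division into cases is modeled on \cite{gaps}, which builds on Sj\"odin \cite{Sj}. Related questions for gradient trajectories and for equilibria are treated in the recent preprints \cite{NO,LD}, which we do not use.

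Appendix~\ref{app:action} bounds the action at a collision, and Appendix~\ref{app:ex} proves Theorem~\ref{thm:sharp}. Appendix~\ref{app:cycles} contains a decomposition lemma. The results that we quote are stated in Appendix~\ref{app:quoted}.

\section{Rescaled equations of motion}\label{sec:resc}

A \emph{Hardy field} is a field of germs of real functions at $+\infty$ that is closed under differentiation; see \cite{Ros}. Its elements are eventually monotone. If $g$ tends to $0$ or $\infty$, then the relations $f=O(g)$ and $f=o(g)$ between its elements may be differentiated. Every Hardy field lies in a maximal one, whose properties are listed in Theorem~\ref{thm:H}. Germs at $t=0^+$ are regarded as germs in the variable $1/t$.

We write $f\lesssim g$ for $f=O(g)$, and $f\asymp g$ if both $f\lesssim g$ and $g\lesssim f$. A subfield of finite transcendence degree over $\R$ has only countably many classes for $\asymp$.

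\begin{definition}
A tuple $z(\tau)$ in a Hardy field is \emph{moderate} if $\log|c|=O(\tau)$ for every nonzero $c$ in the real closure of $\R(z)$.
\end{definition}

\begin{theorem}\label{thm:conv}
Let $F(z,y)$ be semialgebraic and $C^1$ on an open set, and let $z(\tau)$ be moderate. Let $\chi$ and $g$ be continuous, with $\chi\to1$ and $g$ exponentially small. If $y$ solves \eqref{eq:resc}, and both $y$ and $\int_\tau^{\tau+1}|y'|^2$ are bounded, then
\[
\sum_n\Big(\int_n^{n+1}|y'|^2\Big)^{1/2}<\infty .
\]
\end{theorem}

This is proved in Section~\ref{sec:energy}. We first derive the consequence that we need. Let $x$ be as in Theorem~\ref{thm:hardy}. By the Cauchy--Schwarz inequality it has a limit at $0^+$, which we take to be $0$, and $x=O(t^{(1+\nu)/2})$. Put
\[
J_\gamma(t)=\int_0^t|\dot x-\dot\gamma|^2 .
\]

\begin{proposition}\label{prop:lead}
Let $t,\gamma_1,\dots,\gamma_N,j$ lie in a Hardy field, with $\gamma\to0$ and $0<j=O(t^\nu)$. If $0<\limsup J_\gamma/j<\infty$, then some component of $x-\gamma$ has no zeros near $t=0$.
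\end{proposition}

\begin{proof}
We work in a maximal Hardy field. Call a germ \emph{tempered} if its absolute value lies between two powers of $j$. Put $\zeta_0=j/(dj/dt)$ and $\rho_0=(j\zeta_0)^{1/2}$. Then $jt\lesssim\zeta_0\lesssim t$, so $t,\zeta_0,\rho_0$ are tempered.

We perturb the data to make them moderate. Let $\K_1$ be a real closed subfield of finite transcendence degree over $\R$ whose nonzero elements are tempered. Let $h_1$ be bounded by a power of $j$, and let $h_2$ be tempered. Call $\lambda>0$ bad if $h_1+h_2j^\lambda-\theta_\lambda$ is smaller than all powers of $j$ for some $\theta_\lambda\in\K_1$. For bad $\lambda<\lambda'$ we have $\theta_\lambda-\theta_{\lambda'}\asymp h_2j^\lambda$, so only countably many $\lambda$ are bad. For the other $\lambda$, factoring polynomials over $\K_1$ shows that all nonzero elements of $\K_1(h_1+h_2j^\lambda)$ are tempered. The usual bounds on roots extend this to the real closure.

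Using this repeatedly, with a new exponent $\lambda$ each time, define
\[
\zeta=\zeta_0(1+j^\lambda),\quad \rho=\rho_0(1+j^\lambda),\quad \tilde\gamma_i=\gamma_i+\rho_0j^\lambda,\quad
\beta_i=\frac{\zeta^2\ddot{\tilde\gamma}_i}{\rho}+j^\lambda,\quad \beta_0=\frac{\zeta^2\ddot\rho}{\rho}+j^\lambda .
\]
Here we use that a bounded Hardy germ has second derivative $O(t^{-2})$. Introduce the time $d\tau=-dt/\zeta$, so that $\tau=-\log j+O(1)$. As a function of $\tau$, the tuple $z=(\zeta,\rho,\tilde\gamma,\beta,\beta_0)$ is moderate. The function $y=(x-\tilde\gamma)/\rho$ solves \eqref{eq:resc} with
\[
F=\frac{\zeta^2}{\rho^2}U(\tilde\gamma+\rho y)-\ip{\beta}{y}-\frac{\beta_0}{2}|y|^2,\qquad \chi=\zeta\frac{d}{dt}\log\frac{\rho^2}{\zeta}\to1,
\]
and $|g|\lesssim e^{-c\tau}(1+|y|)$ for some $c>0$. The germ $b=-\rho'/\rho=(\chi+\dot\zeta)/2$ has a limit in $[1/2,\infty)$, and
\[
J_{\tilde\gamma}=\int_\tau^\infty\frac{\rho^2}{\zeta}\,|y'-by|^2\,d\tau,\qquad \frac{\rho^2}{\zeta}\asymp j\asymp e^{-\tau}.
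\]
Since $J_{\tilde\gamma}^{1/2}=J_\gamma^{1/2}+o(j^{1/2})$, the function $y'-by$ is bounded in $L^2$ on unit intervals. As $\rho y=-\int_\tau^\infty\rho\,(y'-by)$, the function $y$ is bounded, and so is $\int_\tau^{\tau+1}|y'|^2$. By Theorem~\ref{thm:conv}, $y$ has a limit $y_\infty$ and $\int_\tau^{\tau+1}|y'|^2\to0$. If $y_\infty=0$, then $J_\gamma=o(j)$, contrary to the hypothesis. Hence $x-\gamma=\rho\,(y_\infty+o(1))$ with $y_\infty\neq0$.
\end{proof}

\section{Slow paths near the singular set}\label{sec:slow}

In this section $z(\tau)$ is a moderate tuple in a maximal Hardy field $H$.

\subsection{An integrable rate}

\begin{lemma}\label{lem:kappa}
There is an integrable $\kappa\in H$, $\kappa\ge\tau^{-2}$, such that $(z,\kappa)$ is moderate and $f'=O(\kappa)$ for every bounded $f$ in the real closure $\K$ of $\R(z,\kappa)$.
\end{lemma}

\begin{proof}
Let $\K_0$ be the real closure of $\R(z)$. Consider $\tau$ and those germs among $h$, $\int^\tau h$, $1/\int_\tau^\infty h$, for positive $h\in\K_0$, that tend to infinity. They form countably many classes for $\asymp$. By (H3) there is $\Lambda\in H$ tending to infinity more slowly than the logarithm of each of them. Put $\kappa=\Lambda'/\Lambda^2$.

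No $h\in\K_0$ satisfies $\Lambda^{-C}\le h/\kappa\le\Lambda^C$. Otherwise $\int^\tau h$, or $1/\int_\tau^\infty h$ if $h$ is integrable, would be bounded by a power of $\Lambda$. So $\kappa$ has a new order of magnitude, and every nonzero element of $\K$ is $\asymp h\kappa^r$ with $h\in\K_0$ and $r$ rational. In particular $(z,\kappa)$ is moderate. It also follows that every element of $\K$ tending to zero is $o(1/\Lambda)$, so its derivative is $o(\kappa)$.
\end{proof}

\subsection{Cells and monomials}\label{sub:cells}

Suppose we are given finitely many semialgebraic functions and sets in the variables $z$ and some further scalar variables, the first of which is called $e$. Apply Theorem~\ref{thm:prep} to the last variable. Then apply it to the previous variable and to all functions obtained so far, and so on. Finally put $z=z(\tau)$, with $\tau$ large.

We obtain a finite cylindrical decomposition into cells. On a cell, each variable is either a function of the earlier ones, or equals $\theta\pm u$ with a \emph{coordinate} $u$ that ranges between two \emph{walls} $0\le a<b\le\infty$. We subdivide at $u=1$, so that $a>0$ or $b<\infty$. For the variable $e$ the walls belong to $\K\cup\{\infty\}$, and we also subdivide at $u=\kappa$ and $u=\kappa^3$.

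A \emph{monomial} is a product of a positive element of $\K$ and rational powers of the coordinates. A function is \emph{prepared} if it is zero or equals $\pm\varphi\,\Phi(\varphi_1,\dots,\varphi_l)$. Here $\varphi$ is a monomial, the $\varphi_i$ are bounded monomials, and $\Phi$ is positive and analytic near the closure of their range. ``Bounded'' always means bounded on the cell, uniformly for large $\tau$. The given functions and the finite walls are prepared, in terms of the variables on which they depend. We write $\hat a,\hat b$ for the monomials of the walls.

\subsection{Paths and vertical fields}

A \emph{window} is an interval $I=[\Theta,\Theta_+]$ of length between $1$ and $3$, with $\Theta$ large. We fix a small $\eps>0$. Implied constants do not depend on $\eps$, on the window or on the paths below, but $\Theta$ must be large in terms of $\eps$.

\begin{lemma}\label{lem:path}
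One can construct a path over $I$ that lies in one cell, one variable after another, prescribing each variable at an arbitrary time of $I$. Along it every monomial satisfies $(\log\varphi)'=O(1)$ and $(\log\varphi)''=o(1)$, and every bounded monomial satisfies
\begin{equation}\label{eq:slow}
\varphi\,|(\log\varphi)'|+\varphi\,|(\log\varphi)''|\lesssim\kappa .
\end{equation}
Hence $f'=O(f)$ for prepared $f$, and $f',f''=O(\kappa)$ for bounded prepared $f$.
\end{lemma}

We call these \emph{slow paths}. Along them each monomial changes only by a bounded factor.

\begin{proof}
For positive $c\in\K$, the bound $\log c=O(\tau)$ gives
\begin{equation}\label{eq:base}
(\log c)'=\tau^{-1}\log c+o(1),\qquad(\log c)''=o(1).
\end{equation}
The germ $\omega=(\log c)'$ either satisfies $\omega'=O(\omega)$ or decays faster than exponentially. So for bounded $c$, \eqref{eq:slow} follows from Lemma~\ref{lem:kappa}.

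Suppose that the earlier variables have been treated, and choose the cell that contains the prescribed value of the next one. If this cell is a graph, the path follows it. Otherwise, replacing $u$ by $1/u$ if necessary, we may assume that $b<\infty$ and that $u^2\ge ab$ at the prescribed time. Put $\varrho=a/b$ and define
\[
u=b\eta,\qquad\eta=\lambda+(1-\lambda)\varrho,
\]
with the constant $\lambda\in(0,1)$ that gives the prescribed value. The path stays in the cell, and $\eta\gtrsim\varrho^{1/2}$ on $I$. By \eqref{eq:slow} for $(\hat a/\hat b)^{1/2}$, the first two derivatives of $\log\eta$ are $O(\kappa)$.

Let $\varphi=\varphi_0u^r$, with $\varphi_0$ a monomial in the earlier coordinates, and put $\varphi^+=\varphi_0\hat b^r$. The first two derivatives of $\log\varphi$ and $\log\varphi^+$ then differ by $O(\kappa)$. Suppose that $\varphi$ is bounded. If $r\ge0$, then $\varphi^+$ is bounded and $\varphi\lesssim\varphi^+$. If $r<0$, then $\psi_1=\varphi_0\hat a^r$ and $\psi_2=(\hat a/\hat b)^{|r|/2}$ are bounded, $\varphi\lesssim\psi_1\psi_2$, and $\varphi^+=\psi_1\psi_2^2$. In both cases, for any linear operator $\partial$,
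\begin{equation}\label{eq:ind}
\varphi\,|\partial\log\varphi^+|\lesssim\sum_\psi\psi\,|\partial\log\psi|,\qquad \varphi\lesssim\eta^{|r|},
\end{equation}
where $\psi$ runs over at most two bounded monomials in the earlier coordinates. This completes the induction. The last assertion follows from the chain rule.
\end{proof}

A \emph{vertical field} is a combination $Z$ of the fields $u\,\partial/\partial u$ with constant coefficients. It is tangent to the cell and annihilates $\K$.

\begin{lemma}\label{lem:vert}
There is a rational $\delta\in(0,1/2]$ such that the following holds along any slow path, for the finitely many prepared functions $f\ne0$ under consideration.
\begin{itemize}
\item[(a)] Let $u$ be a coordinate, and put $\varpi=(u/b)^\delta+(a/u)^\delta$. There is a vertical field with bounded coefficients which annihilates the earlier variables and has $Zu=u$, such that $Zf/f=Z\log\varphi+O(\varpi)$, where $\varphi$ is the monomial of $f$. If $f$ is bounded, then $Zf=O(\varpi)$ and $(Zf)'=O(\kappa)$.
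\item[(b)] There is a vertical field such that $D=d/d\tau+Z$ satisfies
\[
Df=f\big(\Theta^{-1}\log|f|+O(\eps)\big).
\]
If $f$ is bounded, then $Df,(Df)'=O(\kappa)$. If $e$ lies on a graph or its coordinate is $O(1)$, then $Ze=O(\kappa^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
We keep the notation of the previous proof. Say that $Z$ \emph{follows the wall} at a coordinate $u$ if $Z\log u=Z\log\hat b$. In that case \eqref{eq:ind} bounds $Z\varphi$, for a bounded monomial $\varphi$, by the values of $Z$ on bounded monomials in the earlier coordinates.

(a) Let $Z$ follow the wall at all later coordinates. It remains to consider a bounded $\varphi=\varphi_0u^r$, for which $Z\varphi=r\varphi=O(\varpi)$. Also $(Z\varphi)'=\varphi'Z\log\varphi=O(\kappa)$. The chain rule gives the assertions.

(b) Let $Z$ follow the wall if $\eta(\Theta)\ge e^{-\eps\Theta}$. Otherwise choose $Z\log u$ so that $D\log u=\Theta^{-1}\log u$ at $\tau=\Theta$. By \eqref{eq:base} and induction, $D\log\varphi=\Theta^{-1}\log\varphi+O(\eps)$ on $I$ for every monomial. In the second case
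\[
Z\log u-Z\log\hat b=O(1+\Theta^{-1}|\log\eta|).
\]
By the second part of \eqref{eq:ind}, this adds only an exponentially small term to $Z\varphi$ when $\varphi$ is bounded. Hence $Z\varphi$ and $(Z\varphi)'=Z\varphi\,(\log\varphi)'$ are $O(\kappa)$, and the chain rule applies again.

Finally let $u=O(1)$ be the coordinate of $e$. If $u>\kappa^3$, then $a\ge\kappa^3$, so $Z$ follows the wall and $Ze=0$. If $u<\kappa^3$, then $Ze=O(u|\log u|)=O(\kappa^2)$.
\end{proof}

\section{Convergence in the rescaled system}\label{sec:energy}

Let $y$ be as in Theorem~\ref{thm:conv}, with values in $\R^N$, and put $k=2^{N+1}$. We apply Section~\ref{sub:cells} to the variables
\[
e\in\R,\quad\xi_0\in\R^N,\quad r\in\R,\quad\xi_1,\dots,\xi_{k+1}\in\R^N,
\]
in this order. The given functions are $r$, the components of $\xi_i$, $\xi_i-\xi_j$ and $(\xi_1-\xi_0)/r$, and $G_i=F(z,\xi_i)-e$. They are set equal to $0$ where undefined. The given sets are the domains of the $G_i$, the sets $|\xi_i|\le\sup|y|$, and the set $r=|\xi_1-\xi_0|$.

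Fix a window $I$ and a slow path $E(\tau)$ of the variable $e$. For any times $\tau^0,\dots,\tau^{k+1}\in I$ we can extend it by slow paths $X_i$ of the $\xi_i$, with
\[
X_i(\tau^i)=y(\tau^i),\qquad r=|X_1-X_0| .
\]
The path $X_0$ depends only on $E$ and $\tau^0$. Along the orbit we write
\[
G=F-E,\qquad\En=F-\tfrac12|y'|^2,\qquad\text{so that}\qquad(\En-E)'=\partial_\tau G-\ip{y'}{\chi y'+g}.
\]
Here $\partial_\tau$ is taken at fixed $y$. Put $\mu_0=\kappa(\Theta)/\eps$. Throughout Sections~\ref{sub:first} and~\ref{sub:mono} we assume that a number $\mu$ with $\mu_0\le\mu\lesssim1$ satisfies
\begin{equation}\label{eq:standing}
\int_I|y'|^2\le\mu^2,\qquad|y'|\le\mu\ \text{ at both ends of }I,\qquad|\En-E|\lesssim\mu^2\ \text{ at one end}.
\end{equation}

\subsection{First estimates}\label{sub:first}

Let $Y_i$ denote either $X_i'$ or $Z\xi_i$, with $Z$ from Lemma~\ref{lem:vert}(a). Then $Y_i-Y_j=O(|X_i-X_j|)$, and $X_j',Y_j'=O(\kappa)$. Therefore
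\begin{equation}\label{eq:lip}
|Y_i(\tau^i)-Y_j(\tau^j)|\lesssim|X_i-X_j|(\tau^i)+\kappa|\tau^i-\tau^j|\lesssim\Big|\int_{\tau^j}^{\tau^i}(|y'|+\kappa)\Big| .
\end{equation}
We use the last expression as a metric on $I$.

\begin{lemma}\label{lem:V}
There is a Lipschitz map $V:I\to\R^N$ with
\[
|V|\lesssim\kappa,\qquad|V'|\lesssim|y'|+\kappa,\qquad\partial_\tau G+\ip{V}{\nabla F}=O(G).
\]
Moreover $\En-E=O(\mu^2+\kappa|y'|)$ on $I$, and so $\int_I|G|\lesssim\mu^2$.
\end{lemma}

\begin{proof}
The first and third conditions define a compact convex set of vectors at each time. At any $k$ times the vectors $X_i'(\tau^i)$ lie in these sets, because $G_i'=O(G_i)$, and they satisfy \eqref{eq:lip}. Theorem~\ref{thm:FS} gives $V$. The function $h=\En-E+\ip{V}{y'}$ satisfies
\[
h'=\partial_\tau G+\ip{V}{\nabla F}+O(|y'|^2+\kappa^2)=O(|h|+|y'|^2+\kappa^2).
\]
By Gronwall's inequality and \eqref{eq:standing}, $h=O(\mu^2)$.
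\end{proof}

\begin{lemma}\label{lem:slope}
If $E$ does not lie on a graph, then its coordinate satisfies $u\lesssim\varpi\mu+\mu^2$.
\end{lemma}

\begin{proof}
Take the field of Lemma~\ref{lem:vert}(a) for this coordinate, with the sign for which $Ze=u$. Then $|Z\xi_i|\lesssim\varpi$ and $\ip{Z\xi_i}{\nabla F}=u+O(G)$ at $\tau^i$. By \eqref{eq:lip} and Theorem~\ref{thm:FS} there is a map $Y$ on $I$ with these two properties and $|Y'|\lesssim|y'|+\kappa$. Integration by parts gives
\[
\int_Iu=\int_I\ip{Y}{y''-\chi y'-g}+O(\mu^2)\lesssim\varpi\mu+\mu^2 .\qedhere
\]
\end{proof}

In particular $u=O(1)$, so the last assertion of Lemma~\ref{lem:vert}(b) applies.

\subsection{Monotonicity of the energy}\label{sub:mono}

The term $\partial_\tau G$ may be arbitrarily large near the singular set. The key estimate is a one-sided bound on its integral.

\begin{lemma}\label{lem:key}
There is $C_0$, independent of $\eps$, such that
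\[
(\En-E)(\Theta_+)-(\En-E)(\Theta)\le-\frac12\int_I|y'|^2+C_0\eps\mu^2 .
\]
\end{lemma}

\begin{proof}
It suffices to show that $\int_I\partial_\tau G\le C\eps\mu^2$. Note that the logarithms of $\mu_0$ and $\mu$ are $O(\log\Theta)$, and that $\log\Theta\le\eps\Theta$.

\emph{Step 1. A curve in space-time.} Identify $\R^N$ with $\R^N\times\{0\}\subset\R^{N+1}$, and put
\[
w(\tau)=\Big(y(\tau)-\int_\Theta^\tau V,\ \mu_0\tau\Big),\qquad v=|w'|\asymp|y'|+\mu_0 .
\]
Then $w''=\nabla F+O(v)$. Let $\ell\in[0,L]$ be the arc length of $w$, so that $\mu_0\le L\lesssim\mu$. Let $\sigma_{ij}$ be the arc length between $\tau^i$ and $\tau^j$. The vectors $Q_i=(X_i'(\tau^i)-V(\tau^i),\mu_0)$ satisfy
\[
|Q_i|\lesssim\mu_0,\qquad|Q_i-Q_j|\lesssim\sigma_{ij},\qquad\ip{Q_i}{\nabla F}=O(G)\ \text{ at }\tau^i .
\]
Between $\tau^j$ and $\tau^i$, the vectors $X_j'-X_i'(\tau^i)$ and $V-V(\tau^i)$ are $O(\min(\sigma_{ij},\mu_0))$. Hence
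\begin{equation}\label{eq:secant}
(X_i-X_j)(\tau^i)+(\tau^i-\tau^j)Q_i=w(\tau^i)-w(\tau^j)+O\big(\min(\sigma_{ij},\mu_0)\,|\tau^i-\tau^j|\big).
\end{equation}

\emph{Step 2. Two families of test vectors.} First take at most $k$ times $\tau^1<\tau^2<\cdots$, and write $\sigma_i=\sigma_{i,i+1}$. Let $D$ be as in Lemma~\ref{lem:vert}(b), and put $V_i=D\xi_i(\tau^i)$. Apply that lemma to the components of $\xi_{i+1}-\xi_i$, which are $O(\sigma_i)$. Since $\kappa|\tau^{i+1}-\tau^i|\lesssim\eps\sigma_i$, we get
\[
-\Theta(V_{i+1}-V_i)=\log(1/\sigma_i)\,(X_{i+1}-X_i)(\tau^{i+1})+O(\eps\Theta\sigma_i).
\]
Put $S_i=\sum_{j<i}\log(1/\sigma_j)(\tau^{j+1}-\tau^j)$. As $\sigma_j\ge\mu_0(\tau^{j+1}-\tau^j)$, each term is $O(\log\Theta)$. By \eqref{eq:secant}, and by the same lemma applied to $G_i$, the vectors $W_i=-\Theta V_i+S_iQ_i$ satisfy
\begin{equation}\label{eq:W}
\begin{gathered}
|W_i|\lesssim\eps\Theta\mu,\qquad W_{i+1}-W_i=\log(1/\sigma_i)\big(w(\tau^{i+1})-w(\tau^i)\big)+O(\eps\Theta\sigma_i),\\
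\ip{W_i}{\nabla F}=\Theta\,\partial_\tau G-G\log|G|+O\big(\eps\Theta(|G|+\mu^2)\big)\quad\text{at }\tau^i .
\end{gathered}
\end{equation}

Next take arbitrary times $\tau^0,\dots,\tau^{k+1}$, and let $\sigma=\sigma_{01}$. We claim that there are vectors $Y_i$ with
\begin{equation}\label{eq:Y}
\begin{gathered}
|Y_i|\lesssim\mu,\qquad|Y_i-Y_j|\lesssim\sigma_{ij},\qquad\ip{Y_i}{\nabla F}=O(G)\ \text{ at }\tau^i,\\
Y_1=w(\tau^1)-w(\tau^0)+O\big(\sigma\,\vartheta_{\tau^0}(\sigma)\big).
\end{gathered}
\end{equation}
Here $\vartheta_{\tau^0}(\sigma)=\sum_R\min(\sigma/R,R/\sigma)^{\delta'}$, with a fixed $\delta'\in(0,1]$ and boundedly many radii $R>0$ that depend only on $\tau^0$, in a Borel way. In particular
\begin{equation}\label{eq:theta}
\int_0^\infty\vartheta_{\tau^0}(\sigma)\,\frac{d\sigma}{\sigma}\lesssim1 .
\end{equation}

To prove the claim, consider the finitely many cells for $r$ that lie over the cell of $(E,X_0)$. If $r$ is zero, or comparable to a monomial in $(e,\xi_0)$, take $Z=0$. In the latter case include the value of this monomial at $\tau^0$ among the radii. Otherwise $r\asymp\varphi_0u^\lambda$, where $u$ is the coordinate of $r$ and $\lambda\ne0$. Then include the finite positive values of $\varphi_0\hat a^\lambda$ and $\varphi_0\hat b^\lambda$ at $\tau^0$, and let $Z$ be $1/\lambda$ times the field of Lemma~\ref{lem:vert}(a). Apply that lemma to $r$ and to $(\xi_1-\xi_0)/r$. In all cases we get
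\[
Ze=0,\qquad Z\xi_0=0,\qquad Z\xi_1=X_1-X_0+O(r\,\vartheta_{\tau^0}(r)).
\]
At $\tau^1$ we have $r\lesssim\sigma$, and $r\vartheta_{\tau^0}(r)$ is nondecreasing in $r$. Put $Y_i=Z\xi_i(\tau^i)+(\tau^1-\tau^0)Q_i$. The error in \eqref{eq:secant} is $O(\sigma\min(\sigma/\mu_0,\mu_0/\sigma))$, so we add $\mu_0$ to the radii. Now \eqref{eq:Y} follows from \eqref{eq:lip} and \eqref{eq:secant}.

\emph{Step 3. Cycles.} Divide $I$ by points $t_1=\Theta<\dots<t_M=\Theta_+$ into arcs of equal length $h$. We shall let $h\to0$ with the window fixed. Let $p=w'(t_j)$ on $[t_j,t_{j+1})$, and $p=0$ outside $[\Theta,\Theta_+)$. The jump of $p$ at $t_j$ is
\[
f_j=d_j\nabla F(t_j)+r_j,
\]
where $d_j=t_j-t_{j-1}$ for $1<j<M$ and $d_1=d_M=0$. By \eqref{eq:standing}, $\sum|r_j|\lesssim\mu$ for small $h$. So the numbers $g_j=d_j(|G(t_j)|+\mu^2)+\mu|r_j|$ have sum $O(\mu^2)$.

By Lemma~\ref{lem:cycles}, $p=\sum_cp^c$ and $\sum_c|p^c|\lesssim|p|$ pointwise. Each $p^c$ is a compactly supported step function with at most $k$ jumps $c_jf_j$, where $c_j\ge0$ and $\sum_cc_j=1$. We call the arcs between consecutive jumps of $p^c$ its \emph{flights}. On the $i$-th flight, let $P_i$ be the value of $p^c$, let $\sigma_i$ be the length, and let $\Delta_iw$ be the increment of $w$. Put
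\[
\Gamma(c)=\sum_i|P_i|\sigma_i+\sum_jc_jg_j,\qquad\text{so that}\qquad\sum_c\Gamma(c)\lesssim\mu^2 .
\]

Pair the jumps of $p^c$ with the vectors \eqref{eq:W}, sum by parts, and sum over $c$. Since $\log L=O(\log\Theta)$, we obtain
\begin{equation}\label{eq:sum}
\sum_jd_j\big(\Theta\,\partial_\tau G-G\log|G|\big)(t_j)=-\Sigma+O(\eps\Theta\mu^2),\qquad\Sigma=\sum_c\sum_i\log\frac L{\sigma_i}\,\ip{P_i}{\Delta_iw}.
\end{equation}

From now on we label points of $I$ by arc length. Let $\ell^1$ lie in the $i$-th flight of $p^c$, let $\ell^0$ be arbitrary, and put $\sigma=|\ell^1-\ell^0|$. Apply \eqref{eq:Y} to these two points and the jump points of $p^c$. Pair the jumps up to $\ell^1$ with the corresponding vectors and sum by parts. This gives $\ip{P_i}{Y_1}=O(\Gamma(c))$, and hence
\begin{equation}\label{eq:orth}
|\ip{P_i}{w(\ell^1)-w(\ell^0)}|\lesssim\sigma\,\vartheta_{\ell^0}(\sigma)|P_i|+\Gamma(c).
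\end{equation}

\emph{Step 4. A lower bound for $\Sigma$.} For $\sigma\in[h,L]$ and $\ell\in[0,L-\sigma]$ put $\bar w=(w(\ell+\sigma)-w(\ell))/\sigma$, so that $|\bar w|\le1$. Let $\ell^1$ be the one of the points $\ell,\ell+\sigma$ at which $|p|$ is smaller, and let $\ell^0$ be the other.

Split $\int\ip{p^c(\ell^1)}{\bar w}\,d\ell$ according to the flight that contains $\ell^1$. A flight with $\sigma_i>\sigma$ contributes $\ip{P_i}{\Delta_iw}+O(\sigma|P_i|)$. For the other flights we use \eqref{eq:orth}; each corresponds to a set of $\ell$ of measure at most $2\sigma_i$. Therefore
\begin{multline*}
\sum_{\sigma_i\le\sigma}\ip{P_i}{\Delta_iw}=\int\ip{p^c}{dw}-\int\ip{p^c(\ell^1)}{\bar w}\,d\ell\\
+O\Big(\sum_{\sigma_i>\sigma}\sigma|P_i|+\sum_{\sigma_i\le\sigma}\frac{\sigma_i}{\sigma}\Gamma(c)+\int\vartheta_{\ell^0}(\sigma)|p^c(\ell^1)|\,d\ell\Big).
\end{multline*}
Integrate with respect to $d\sigma/\sigma$ over $[h,L]$ and sum over $c$. The left side becomes $\Sigma$. The first two errors give $O(\sum_c\Gamma(c))=O(\mu^2)$. The third also gives $O(\mu^2)$, by \eqref{eq:theta} and because $\sum_c|p^c(\ell^1)|\lesssim|p(\ell^0)|$.

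We have $\ip{p(\ell^1)}{\bar w}\le|p(\ell^1)|$. Also $\ip{p}{dw/d\ell}=|p|+O(h)$, with a constant that depends on the window. So for small $h$
\[
\Sigma\ge\int_0^Ld\ell\int_h^L\big(|p(\ell)|-|p(\ell+\sigma)|\big)_+\frac{d\sigma}{\sigma}-O(\mu^2).
\]
Let $A=\int|p|\,d\ell$, so that $\mu_0^2\le A\lesssim\mu^2$. Restricting the inner integral to $\sigma\ge A/|p(\ell)|$ shows that it is at least $|p(\ell)|\big(\log(L|p(\ell)|/A)-1\big)$. Thus
\[
\Sigma\ge\int|p|\log|p|\,d\ell-O(\mu^2\log\Theta).
\]

\emph{Step 5. Conclusion.} Letting $h\to0$ in \eqref{eq:sum}, we obtain
\[
\Theta\int_I\partial_\tau G\le\int_I\big(G\log|G|-v^2\log v\big)\,d\tau+O(\eps\Theta\mu^2).
\]
By Lemma~\ref{lem:V}, $G=v^2/2+O(\mu^2+\mu v)$. Hence the integrand on the right is $O((v^2+\mu^2)\log\Theta)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conv}}

Fix a small $\eps\le1/(12C_0)$. From now on constants may depend on $\eps$.

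We first define a control function. On a cell for $e$ that is not a graph, put $\psi=1/\kappa$ if $u<\kappa$, and $\psi=\varpi/u$ if $u>\kappa$. Let $\Psi(\tau,e)=\int_{-\infty}^e\psi\,de$. Then $0<\psi\le2/\kappa$, and $\Psi$ is bounded. On each cell $\Psi$ is a linear combination of bounded monomials. So it changes by $O(\kappa)$ along a slow path.

Suppose that \eqref{eq:standing} holds. We claim that $\psi\gtrsim1/\mu$ along $E$, unless $E$ lies on a graph. This is clear if $u<\kappa$. Otherwise $\varpi\gtrsim u^{1/2}$, because $u=O(1)$ and the cells are subdivided at $1$. The claim then follows from Lemma~\ref{lem:slope}.

Let $\tau_n$ minimize $|y'|$ on $[2n,2n+1]$, and put
\[
A_n=\int_{\tau_n}^{\tau_{n+1}}|y'|^2,\qquad\mu_n^2=\eps^{-2}\kappa(\tau_n)^2+A_{n-1}+A_n+A_{n+1},\qquad e_n=\En(\tau_n)+C_0\eps(A_{n-1}-A_n).
\]
On the window $[\tau_n,\tau_{n+1}]$, let $E$ be the slow path with $E(\tau_n)=e_n$. Then \eqref{eq:standing} holds with $\mu=\mu_n$. The correction in $e_n$ cancels the terms $A_{n\pm1}$ in Lemma~\ref{lem:key}, which gives
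\[
e_{n+1}\le E(\tau_{n+1})-\tfrac14A_n+O(\kappa^2).
\]
By Lemma~\ref{lem:V}, every number between $E(\tau_{n+1})-A_n/4$ and $E(\tau_{n+1})$ is within $O(\mu_n^2)$ of $\En(\tau_{n+1})$. So the claim applies to the slow paths that end at these numbers. For some $c>0$ we get
\[
\Psi(\tau_{n+1},e_{n+1})\le\Psi(\tau_n,e_n)-c\,A_n/\mu_n+O(\kappa(\tau_n)).
\]
Hence $\sum A_n/\mu_n<\infty$. By the Cauchy--Schwarz inequality,
\[
\Big(\sum_{n\le m}A_n^{1/2}\Big)^2\lesssim\sum_{n\le m}\mu_n\lesssim1+\sum_{n\le m}A_n^{1/2},
\]
so $\sum A_n^{1/2}<\infty$. \qed

\section{Touching a function by a Hardy germ}\label{sec:touch}

In this section all germs are germs at $+\infty$ in a variable $s$.

\begin{proposition}\label{prop:touch}
Let $H$ be a maximal Hardy field, $\mathcal K\subset H$ a countable set, and $f$ a continuous germ. Put $B=\{b\in H:f<b\text{ eventually}\}$ and $A=H\setminus B$. Suppose that both sets are nonempty, that $A$ has no largest element, and that $B$ has no smallest element. Then some Hardy field contains $\mathcal K$ and a germ $g\ge f$ such that $g(s)=f(s)$ for arbitrarily large $s$.
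\end{proposition}

We shall obtain $g$ as the output of a control system associated with the cut $(A,B)$.

\subsection{A sequence of cuts}

By a \emph{cut} we mean a partition of $H$ into a lower and an upper part, with the properties assumed for $A$ and $B$. It is \emph{centered} if it is the upper or the lower edge of a coset $a+\W$ of a convex additive subgroup $\W\ne0$.

Suppose that a cut is not centered. Then for each $a\in H$ there is $m\ne0$ such that the cut lies between $a+m$ and $a+2m$. Replacing $a$ by $a+cm$, with a suitable real $c$, makes the new $m$ of smaller order. So the balls $\{y:y-a=O(m)\}$ form a nest with empty intersection. We call such a cut \emph{immediate}. Property (H4) applies to it.

Let $\cut_0=(A,B)$. Whenever $\cut_i$ is centered, at $a_i+\W_i$, put $\epsilon_i=1$ for the upper edge and $\epsilon_i=-1$ for the lower one. Introduce variables by
\begin{equation}\label{eq:chain}
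y_i=a_i+\epsilon_iu_i,\qquad u_0=e^{y_1},\qquad u_i'=e^{y_{i+1}}\quad(i\ge1).
\end{equation}
Define $\cut_{i+1}$ as the cut whose lower part consists of those $y_{i+1}\in H$ for which $u_i\in\W_i$. For $i\ge1$ the cut $\cut_i$ is invariant under real translations. So $\W_i\supset\R$, and constants of integration do not affect the definition.

Fix a level $k$ and initial values of $u_1,\dots,u_{k-1}$. Then \eqref{eq:chain} determines an \emph{output} $y_0$ from a \emph{control} $y_k$. The dependence is continuous and monotone, and $y_0(s)$ depends only on the control up to time $s$. If the control is eventually an element of $H$, then so is the output. The output lies in $A$ or in $B$ according to the side of $\cut_k$ on which the control lies. We call these sides the $A$-side and the $B$-side.

\subsection{Requirements that produce a Hardy field}

For every large $n$ we define a level $k$, an interval $I_n\subset H$ around $\cut_k$, a class of \emph{slow} functions $\theta$ with values in $[0,1]$, and an $n$-th \emph{requirement}. They will have the following properties.
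\begin{itemize}
\item[(P1)] For $\beta,\beta'\in I_n$ and from some time on, every control $\beta+\theta(\beta'-\beta)$ with slow $\theta$ preserves the $n$-th requirement. Slow functions can pass between $0$ and $1$ in finite time, starting at any time.
\item[(P2)] If the control is eventually an element of $H$ close enough to $\cut_k$, then the output eventually meets requirement $n+1$, with its control in $I_{n+1}$.
\item[(P3)] If an output meets the $n$-th requirement on $[s_n,s_{n+1}]$ for all large $n$, where $s_n\to\infty$, then it lies in a Hardy field containing $\mathcal K$.
\end{itemize}
Enlarging $\mathcal K$, we assume that it is a countable Hardy field that contains all the $a_i$ and the logarithms of its positive elements. A germ generates a Hardy field over $\mathcal K$ if it is eventually $C^n$ for each $n$, and every differential polynomial over $\mathcal K$ in it is eventually zero or eventually nonzero.

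\medskip\noindent\emph{Case 1: the sequence ends with an immediate cut $\cut_k$.}
Enumerate the nonzero differential polynomials over $\mathcal K$ as $P_1,P_2,\dots$, with $P_n$ of order at most $n$. The $n$-th requirement is that $y_k$ is $C^n$ and that $P_1(y_k),\dots,P_n(y_k)$ do not vanish. Apply (H4) to $P_1,\dots,P_n$, with a common $\phi$, and let $I_n$ be the intersection of the resulting intervals. Call $\theta$ slow if its first $n$ derivatives with respect to $\int\phi$ exist, are continuous, and are bounded by $1$.

Bounded elements of $H$ also have bounded derivatives with respect to $\int\phi$, so (P1) holds. Property (P2) is clear. In (P3), $y_k$ generates a Hardy field over $\mathcal K$. By (H1), any maximal Hardy field containing it also contains $y_0$.

\medskip\noindent\emph{Case 2: all the cuts are centered.}
Let $i\ge1$ and $u>\W_i$. Then $\log u'$ lies above $\cut_{i+1}$. On the other hand $\log(u'/u^2)$ lies below it, because $u'/u^2$ is integrable. Hence
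\begin{equation}\label{eq:logW}
u>\W_i\ \Longrightarrow\ \log u>\W_{i+1},\qquad\text{and so}\qquad\W_{i+1}\subset\W_i .
\end{equation}

Each $\W_i$, $i\ge1$, contains a germ tending to infinity. Otherwise $\W_i$ and $\W_{i+1}$ both consist of the bounded germs. Put $h=e^{a_{i+1}}$. Either $h$ is integrable and $he^u$ is non-integrable for all $u\to\infty$ in $H$, or $h$ is non-integrable and $he^{-u}$ is integrable for all such $u$. The germs $u=-\frac12\log\int_s^\infty h$ and $u=\log\int^sh$ exclude these two possibilities.

Let $i_0\in[1,\infty]$ be the first index with $\W_{i_0+1}=\W_{i_0}$. If $i_0<\infty$, choose $w\to\infty$ in this group. Whenever $u/w\to\infty$ in $H$, we have $u/w\le u'/w'\le u^2$. With \eqref{eq:logW}, this shows that $\cut_{i_0+1}$ is the upper edge of $\log w'+\W_{i_0}$. The same cut then repeats forever, and we may choose the centers so that
\begin{equation}\label{eq:wide}
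u_i'=w'e^{u_{i+1}}\qquad(i\ge i_0).
\end{equation}
For $1\le i<i_0$ we add to $\mathcal K$ a positive element of $\W_i\setminus\W_{i+1}$.

Enumerate $\mathcal K$. Let $k=n$, with $n>i_0$ if $i_0$ is finite. The $n$-th requirement is
\begin{equation}\label{eq:req}
p_i<u_i<q_i\quad(1\le i\le n),\qquad u_{i+1}\le u_i/n\quad(i_0\le i<n),
\end{equation}
with $y_0$ of class $C^n$. The germs $p_i\in\W_i$ and $q_i>\W_i$ tend to infinity. They are chosen for $i=1,2,\dots,n$ in turn, so that
\begin{itemize}
\item $(p_i,q_i)$ contains none of the first $n$ elements of $\mathcal K$;
\item $p_{i+1}\le u_{i+1}\le q_{i+1}$ implies $p_i'<u_i'<q_i'$.
\end{itemize}
For $i\ge i_0$ we can, and do, take $p_{i+1}=p_i/n$. For this it suffices that $p_{i_0}$ be large enough in $\W_{i_0}$, since $p_i'/w'\le p_i^2<e^{p_i/n}$.

Let $I_n$ be given by $p_n<u_n<q_n$, and call every continuous $\theta$ slow. If $i_0<\infty$, we modify the system: when the control prescribes the value $\bar u$ for $u_n$, we use
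\[
u_n=\min(\bar u,u_{n-1}/n).
\]
The output still depends continuously and monotonically on the control, by comparison for the scalar equation for $u_{n-1}$. If the control is eventually an element of $I_n$, then eventually $u_n=\bar u$. Indeed, $u_{n-1}$ cannot stay below $n\bar u$, because solutions of $u'=w'e^{u/n}$ blow up. Once it is above, it stays above, because $n\bar u'<w'e^{\bar u}$.

The bounds $p_i<u_i<q_i$ are preserved by the choice of $p_i$ and $q_i$. The inequality $u_n\le u_{n-1}/n$ is built into the system. For smaller $i\ge i_0$, descending induction and \eqref{eq:wide} give
\[
(u_{i+1}-u_i/n)'\le w'\big(e^{u_{i+1}/n}-e^{u_{i+1}}/n\big)<0 .
\]
This proves (P1).

Since each $\W_i$ contains a germ tending to infinity, closeness to the cuts passes through \eqref{eq:chain} in both directions, whatever the constants of integration. For elements of $H$ near the cuts, \eqref{eq:wide} gives $u_{i+1}\le2\log u_i$. This proves (P2).

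In the situation of (P3), each $u_i$ with $i\ge1$ eventually exceeds every element of $\mathcal K\cap\W_i$, and is eventually below every element of $\mathcal K$ above $\W_i$. Hence $u_i\to\infty$, $u_{i+1}=o(u_i)$, and $u_i/|h|$ tends to $0$ or $\infty$ for each nonzero $h\in\mathcal K$. By \eqref{eq:chain}, a differential polynomial in $y_0$ over $\mathcal K$ is a polynomial over $\mathcal K$ in $e^{y_1},e^{y_2},\dots$. The quotient of two different terms has the form $\pm\exp(h+\sum m_iu_i)$, with $h\in\mathcal K$ and integers $m_i$ not all zero. It tends to $0$ or $\pm\infty$. So one term dominates, unless the polynomial is zero. This proves (P3).

\subsection{Proof of Proposition~\ref{prop:touch}}

We construct the output in stages. Before stage $n$ it agrees eventually with some $b\in B$ that meets the $n$-th requirement and has control $\beta\in I_n$. A control on the $B$-side and close to the cut provides the first such $b$. Choose $\beta'$ between $\beta$ and the cut, on the $B$-side, as in (P2). Choose $\beta''\in I_n$ on the $A$-side. Let $s_1$ be so large that (P1) and all the inequalities between these germs hold on $[s_1,\infty)$.

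The control $\beta'$, applied from time $s_1$ to the data of $b$, gives an output $b'$ whose germ is in $B$. Choose $s_2>s_1$ with $b'>f$ on $[s_2,\infty)$. Keep the control $\beta$ until $s_2$, and then move it slowly to $\beta'$. By monotonicity the output is at least $b'$, so it stays above $f$.

After that, use the control $\beta'+\lambda\theta(\beta''-\beta')$ with $\lambda\in[0,1]$, and call the output $y^\lambda$. The slow function $\theta$ rises from $0$ to $1$, stays there for some time, and returns to $0$. If it stayed at $1$ forever, the germ of $y^1$ would lie in $A$. Since $A$ has no largest element, $y^1$ would then be below $f$ at arbitrarily large times. We let $\theta$ return to $0$ only after this has happened once.

Thus $y^0>f$ on $[s_2,\infty)$, while $y^1<f$ somewhere there. All $y^\lambda$ are at least $y^1$, whose germ is in $B$, so they exceed $f$ beyond a common time. By continuity there is $\lambda$ such that $y^\lambda\ge f$ on $[s_2,\infty)$, with equality at some point. By (P2), this $y^\lambda$ agrees eventually with an element of $B$ from which stage $n+1$ can start. We start it after the point of equality, and after time $n$. By (P3), the resulting germ $g$ has the required properties. \qed

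\section{No infinite spin}\label{sec:spin}

\begin{proof}[Proof of Theorem~\ref{thm:hardy}]
We first construct germs $\gamma_1,\dots,\gamma_N$ in a Hardy field containing $t$, such that each $x_i-\gamma_i$ has zeros arbitrarily close to $t=0$. Suppose that $\gamma_1,\dots,\gamma_{i-1}$ have been found, and let $H$ be a maximal Hardy field containing them and $t$. If $x_i-a$ has such zeros for some $a\in H$, take $\gamma_i=a$. Otherwise $x_i$ is eventually comparable with every element of $H$. By (H2), no $|x_i-a|$ is below all positive elements of $H$. So Proposition~\ref{prop:touch} applies to $f=x_i$, and it gives $\gamma_i$.

Since $x=O(t^{(1+\nu)/2})$ and $\gamma_i/t^{(1+\nu)/2}$ has a limit, we have $\gamma=O(t^{(1+\nu)/2})$. Differentiating gives $J_\gamma=O(t^\nu)$.

Suppose that $x\ne\gamma$ as germs. Then $J_\gamma>0$. We claim that some Hardy field contains $t$, $\gamma$ and a germ $j>0$ with
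\[
0<\limsup J_\gamma/j<\infty .
\]
Let $H$ be a maximal Hardy field containing $t$ and $\gamma$, and assume that no $j\in H$ has this property. Define $A$ and $B$ for $f=J_\gamma$ as in Proposition~\ref{prop:touch}. Then $b\in B$ implies $b/2\in B$. By (H2), $A$ has a positive element, and $0<a\in A$ implies $2a\in A$. So the proposition applies and gives $j$.

The quotient $j/t^\nu$ has a limit, which must be finite. By Proposition~\ref{prop:lead}, some component of $x-\gamma$ has no zeros near $t=0$. This contradicts the choice of $\gamma$. Hence $x=\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $x_i(t)=\sqrt{m_i}\,q_i(T-t)$. Since $\alpha$ is rational, the potential is semialgebraic. By Lemma~\ref{lem:action}, Theorem~\ref{thm:hardy} applies. So the coordinates of all bodies lie in a Hardy field, and the components of $\hat q_S$ lie in its real closure. These components are bounded and eventually monotone. Therefore $\hat q_S$ has finite length.
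\end{proof}

\appendix

\section{A bound on the action at a collision}\label{app:action}

\begin{lemma}\label{lem:action}
Let $0<\alpha<2$, and let a solution of \eqref{eq:nbody} end in a collision at time $T$. Then $\int_{T-t}^T|\dot q|^2=O(t^\nu)$ for some $\nu>0$.
\end{lemma}

\begin{proof}
Measure the time $t$ backwards from the collision, and use the mass norm. Let $q^*$ be the limit configuration, $I=|q-q^*|^2$ and $J=\int_0^t|\dot q|^2$. The potential of each cluster is homogeneous about its limit point, and the remaining terms of $U$ are smooth near $q^*$. With conservation of energy this gives
\[
\ddot I=2|\dot q|^2-2\alpha U+O(1)=(2-\alpha)|\dot q|^2+O(1).
\]
Thus $\dot I$ has a limit in $[-\infty,\infty)$ as $t\to0$. The limit is nonnegative, because $I\ge0=I(0)$. Hence $J$ is finite and $\dot I\ge(2-\alpha)J-Ct$.

On the other hand $\dot I^2\le4I\dot J\le4tJ\dot J$. So for large $M$ we have $t\dot J\gtrsim J$ whenever $J\ge Mt$. It follows that $\tilde J=J+Mt$ satisfies $t\,d\tilde J/dt\ge\nu\tilde J$ for some $\nu>0$, and $\tilde J=O(t^\nu)$.
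\end{proof}

\section{Infinite spin for $\alpha\ge2$}\label{app:ex}

We prove Theorem~\ref{thm:sharp}. Identify the plane with $\mathbb C$, and measure $t$ backwards from the collision.

For $\alpha=2$, the relative position of two attracting bodies solves $\ddot x=-Kx/|x|^4$. For $K=\frac14+\omega^2$ this has the solution $x=t^{1/2+i\omega}$. Adding a distant uncoupled body makes the collision partial.

Let $\alpha>2$ and $\beta=2/(2+\alpha)<1/2$. Bodies $1,2,3$ have unit masses and a common mutual coupling $c$. Body $4$ has a small mass $m_4$, and $c_{i4}=-1$ for $i\le3$. Let $\xi=(1,e^{2\pi i/3},e^{4\pi i/3},0)$. For a suitable $c$, independent of $m_4$, the curve $t^\beta\xi$ is a solution. The linearized equation along it is $t^2\ddot\eta=\mathcal A\eta$, where $\mathcal A$ is the Hessian of $U$ at $\xi$ in the mass metric.

The block of $D^2U(\xi)$ belonging to body $4$ is $-\frac32\alpha^2$ times the identity. So, as $m_4\to0$, two eigenvalues of $\mathcal A$ tend to $-\infty$, and their invariant plane projects isomorphically onto the plane of body $4$. The threefold symmetry acts on this plane as a rotation, so the two eigenvalues coincide. For small $m_4$ they equal $-\frac14-\omega^2$ with $\omega>0$. Hence there is a linearized solution $\eta=O(t^{1/2})$ with $\eta_4=t^{1/2+i\omega}$.

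Add bodies $5,6,7$ of unit mass, with $c_{45}=1$, $c_{67}=-1$, and all other new couplings zero. Choose $0<\eps<\frac12-\beta$ such that $\frac12+\eps$ is not the real part of any $\lambda$ with $\lambda(\lambda-1)\in\operatorname{spec}\mathcal A$. We claim that there is a solution with
\[
(q_1,\dots,q_4)=t^\beta\xi+\eta+O(t^{1/2+\eps}),\qquad(q_5,q_6,q_7)=(1,1,2)+O(t^2).
\]
The operator $t^2\partial_t^2-\mathcal A$ has a right inverse on functions that are $O(t^{1/2+\eps})$ on $(0,t_0]$, with norm independent of $t_0$. To obtain it, diagonalize and integrate each mode from $0$ or from $t_0$. The nonlinear remainder is $O(t^{1-\beta})$, with Lipschitz constant $O(t^{1/2-\beta})$, and the force from body $5$ adds $O(t^2)$. For bodies $5,6,7$ we integrate twice from $0$, and use the norm $\sup|q_j(t)-q_j(0)|/t$. For small $t_0$ this defines a contraction, which proves the claim.

Let $f(x)=\nabla|x|^{-\alpha}$. Then
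\[
\ddot q_5-\ddot q_6=f(q_5-q_4)-f(q_7-q_6)=-Df(1)\,t^{1/2+i\omega}+O(t^{1/2+\eps}).
\]
Integrating twice, we get $q_5-q_6=-Df(1)\big(Ct^{5/2+i\omega}\big)+O(t^{5/2+\eps})$ with $C\ne0$. The real linear map $Df(1)$ is invertible. So the cluster $\{5,6\}$ makes infinitely many turns. \qed

\section{Decomposition into cycles}\label{app:cycles}

Let $f_1,\dots,f_M\in\R^{N+1}$ have sum zero, and put $k=2^{N+1}$. A \emph{cycle} is a vector $c\in[0,\infty)^M$ with at most $k$ nonzero entries and $\sum c_jf_j=0$. Write $p_j=f_1+\dots+f_j$ and $p_j^c=c_1f_1+\dots+c_jf_j$.

\begin{lemma}\label{lem:cycles}
There are finitely many cycles with sum $(1,\dots,1)$ such that $\sum_c|p_j^c|\le C|p_j|$ for all $j<M$. Here $C$ is the constant of Theorem~\ref{thm:FS} for $\R^{N+1}$.
\end{lemma}

\begin{proof}
Consider the convex cone generated by the pairs $(c,h)$, where $c$ is a cycle and $h_j\ge|p_j^c|$ for $j<M$. It is a finite sum of closed cones in an orthant, so it is closed. If the lemma fails, separation gives reals $b_j$ and $\omega_j\ge0$ such that
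\[
\sum b_jc_j\le\sum\omega_j|p_j^c|\ \text{ for all cycles},\qquad\sum b_j>C\sum\omega_j|p_j| .
\]
We may assume that all $\omega_j>0$. Place the indices on a line, with distance $\omega_j$ between $j$ and $j+1$.

Let $c\ge0$ be supported in a set of at most $k$ indices. The supremum of $\sum c_j\ip{f_j}{V_j}$ over $1$-Lipschitz maps $V$ on this set equals $\sum\omega_j|p_j^c|$ if $c$ is a cycle, and is infinite otherwise. By separation again, on each such set some $1$-Lipschitz map satisfies $\ip{f_j}{V_j}\ge b_j$.

Intersect these half-spaces with a large ball and apply Theorem~\ref{thm:FS}. We get a $C$-Lipschitz map that satisfies all the inequalities. Summation by parts gives $\sum b_j\le C\sum\omega_j|p_j|$, a contradiction.
\end{proof}

\section{Three quoted theorems}\label{app:quoted}

\begin{theorem}[{\cite[Theorem 1.1]{FS}}]\label{thm:FS}
Let a nonempty compact convex subset of $\R^m$ be assigned to each point of a metric space. Suppose that on every subset with at most $2^m$ points there is a $\lambda$-Lipschitz selection. Then there is a $C\lambda$-Lipschitz selection on the whole space, where $C$ depends only on $m$.
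\end{theorem}

The next statement is the preparation theorem of Lion and Rolin \cite{LR}. Its semialgebraic form is the case of algebraic power series in Miller's theorem \cite{Mil}.

\begin{theorem}\label{thm:prep}
Given finitely many semialgebraic functions and sets in $\R^m\times\R$, there is a finite partition into semialgebraic cells that is compatible with the sets and has the following property. Each cell is either a graph over its base, or has the form $\{(x,\theta(x)\pm u):a(x)<u<b(x)\}$ over its base, with a fixed sign and $0\le a<b\le\infty$. On a cell of the second kind, each function is zero or equals
\[
c(x)\,u^r\,\Phi\big(c_1(x)u^{r_1},\dots,c_l(x)u^{r_l}\big).
\]
Here the exponents are rational, $\theta,a,b,c,c_i$ are semialgebraic, and the arguments of $\Phi$ are bounded. The function $\Phi$ is analytic and positive near the closure of their range.
\end{theorem}

\begin{theorem}\label{thm:H}
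Let $H$ be a maximal Hardy field.
\begin{itemize}
\item[(H1)] $H$ contains $\R$, is real closed, and is closed under integration, exponentiation, and logarithms of positive elements.
\item[(H2)] No continuous germ eventually dominates every element of $H$.
\item[(H3)] If $A<B$ are countable subsets of $H$, then $A<h<B$ for some $h\in H$.
\item[(H4)] Let a cut of $H$ be determined by a nest of balls $\{y:y-a=O(m)\}$ with empty intersection, and let $P\ne0$ be a differential polynomial over $H$. Then there are $a,m\in H$, with the cut between $a-m$ and $a+m$, such that the following holds for all sufficiently small positive non-integrable $\phi\in H$. Write $P(a+mY)$ as a polynomial in $Y$ and its derivatives with respect to $\int\phi$. Then the constant term is nonzero, and all other coefficients are of smaller order.
\end{itemize}
\end{theorem}

Property (H1) is classical \cite{Ros}. Property (H2) is due to Boshernitzan \cite{Bos}; see also \cite[Theorem 5.1]{gaps}. Property (H3) is \cite[Theorem A]{gaps}. Property (H4) says that $P$ has Newton degree $0$ in the cut. Indeed, $H$ is $\omega$-free and newtonian by the main theorem of \cite{max}. So it has no proper immediate differentially algebraic asymptotic extension \cite[Theorem 14.0.2]{ADH}. A positive Newton degree would produce one \cite[Lemmas 11.4.8 and 11.4.12]{ADH}.

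\end{document}
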